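\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cor}{\mathbf{k}}
\newcommand{\ii}{\sqrt{-1}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\shc}{\mathcal{C}}
\newcommand{\shh}{\mathcal{H}}
\newcommand{\shl}{\mathcal{L}}
\newcommand{\shm}{\mathcal{M}}
\newcommand{\shn}{\mathcal{N}}
\newcommand{\shu}{\mathcal{U}}
\newcommand{\DC}{\mathrm{D}}
\newcommand{\BDC}{\mathrm{D}^b}
\newcommand{\rsect}{R\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\colon}
\newcommand{\Rhom}{\operatorname{R\mathcal{H}om}}
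\newcommand{\ext}{\operatorname{\mathcal{E}xt}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\mo}{m}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\car}{char}
\DeclareMathOperator{\Bic}{Bic}
\DeclareMathOperator{\Lag}{Lag}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Morse index and microfunction solutions]
{Morse index of microsupports and vanishing of microfunction solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  For a linear system with analytic coefficients, Sato, Kawai and
  Kashiwara bounded the degrees of the complex of microfunction
  solutions by the signature of a Levi form. This form is built from
  the differentials of the equations of the characteristic variety, and
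  it often gives no information at singular points.

  We prove such bounds for all coherent $\D$-modules, whatever the
  singularities and the multiplicities, under a sign condition on the
  limits of the bicharacteristic spaces. For the upper bound the form
  may degenerate. In particular every holomorphic system on a complex
  manifold is solvable in the microfunctions of the underlying real
  manifold. The proof rests on a Morse index theorem which holds for
  all sheaves, constructible or not.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a complex manifold. The complexes $\mu hom(F,\O_X)$
of~\cite{KS90} are the spaces in which one looks for microlocal
solutions of linear equations. Their module structure is studied
in~\cite{KSIW06} and, in the tempered case, by Guillermou
in~\cite{G08}. The basic example is $F=\C_M$, for a real analytic
manifold $M$ with complexification $X$, which gives the sheaf $\shc_M$
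of microfunctions.

Given a coherent $\D_X$-module $\shm$, one first wants to know in which
degrees $\Rhom_{\D_X}(\shm,\shc_M)$ has cohomology. Vanishing in degree
$0$ means analytic hypoellipticity and vanishing in positive degrees
means solvability. The fundamental answer is due to Sato, Kawai and
Kashiwara~\cite[Ch.~III, \S2.3]{SKK73}. At a point $p\in T^*_MX$ the
space $T_pT^*X$ carries a Hermitian form $\shl$, the generalized Levi
form. They bound the degrees by the signature of $\shl$ on the
Hamiltonian vectors of the functions which vanish on the characteristic
variety $V$. If $V$ is smooth these vectors form the bicharacteristic
space $(T_pV)^\perp$. For simple characteristics the result was refined
in~\cite{Tr84,KS85b,DZ95}. The parallel problem for holomorphic
solutions at a boundary is studied in~\cite{P77,T89}.

\medskip

At a singular point of $V$ there may be no such vector except $0$, as
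happens for a single equation. Only special classes of singular
varieties have been treated, for example certain unions of two
components~\cite{KKO74}, micro-hyperbolic systems~\cite{KS79} and
holonomic systems with positive characteristic variety~\cite{HS90}. The
results of~\cite{KMS03} hold for any $V$, but they are of first order
and do not see the Levi form. The difficulty is that there is no normal
form for $\shm$ at such a point.

We will see that the singular points need not be examined. We call
\emph{bicharacteristic space of $V$ at $p$} any limit of spaces
$(T_{p'}V)^\perp$, for regular points $p'$ tending to $p$. The signature
of $\shl$ on these spaces is enough to bound the degrees.

\medskip

The reason is a property of sheaves. Let $F$ be a complex of sheaves on
a real manifold and $\varphi$ a function. If $F$ is constructible,
stratified Morse theory computes the local cohomology of $F$ along
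$\{\varphi\geq0\}$ by moving $d\varphi$ to generic points of the
Lagrangian set $\MS(F)$. For a general $F$ the set $\MS(F)$ is not
Lagrangian and its singular points cannot be avoided. We show that each
cohomology class of lowest degree selects a piece of Lagrangian inside
$\MS(F)$, on which the Morse index makes sense.

Here is how it is obtained. Taking the maximum of $r+1$ functions lowers
the index by at most $r$. By induction on the degree, this gives exactly
the vanishing which makes a class of lowest degree behave like a section
of a sheaf: it is zero on a union of sublevel sets as soon as it is zero
on each of them. Hence the class has a support. The support function of
this set is concave. At a point where it is twice differentiable it
defines a Lagrangian plane of index $0$ tangent to $\MS(F)$.

Touching the support of an actual section by a hypersurface is the
method of~\cite{KMS03}. The use of linear perturbations together with
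Alexandrov's theorem comes from the theory of viscosity
solutions~\cite{J88}. The loss of eigenvalues at corners is familiar in
the theory of $q$-convexity.

We obtain the following result (see Theorem~\ref{thm:index}, where the
index is defined).
\begin{theorem}
  Let $F$ be a bounded complex of sheaves on a real manifold,
  concentrated in degrees $\geq0$. Let $\varphi$ be a $C^\infty$
  function with $\varphi(x)=0$ and
  $H^j(\rsect_{\{\varphi\geq0\}}F)_x\neq0$. Then there exist points
  $p_\nu\in\MS(F)$ tending to $d\varphi(x)$ and Lagrangian planes
  $\lambda_\nu$, contained in the tangent cones of $\MS(F)$ at $p_\nu$,
  which tend to a plane of Morse index $\leq j$ with respect to
  $\varphi$.
\end{theorem}

For the holomorphic solutions of $\shm$ the same argument can be
combined with the local vanishing theorem of Andreotti and Grauert. This
gives lower bounds along any real hypersurface, and upper bounds follow
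by Serre duality (Theorem~\ref{thm:hyp}). A contact transformation then
gives our main result, of which Theorem~\ref{thm:main} is a more precise
version. We set $V_k=\car\ext^k_{\D_X}(\shm,\D_X)$. For a single
equation the only non-empty $V_k$ is $V$.
\begin{theorem}
  Let $\shm$ be a coherent $\D_X$-module and let $p\in T^*_MX$ be
  outside the zero section. Assume that $\shl$ has at least $q$ negative
  eigenvalues and at most $q'$ non-positive eigenvalues on each
  bicharacteristic space of $V$ and of the $V_k$ at $p$. Then
  $$
  \ext^j_{\D_X}(\shm,\shc_M)_p=0
  \qquad\text{for $j<q$ and for $j>q'$.}
  $$
\end{theorem}
Theorem~\ref{thm:main} also gives the upper bound under a degenerate
sign condition, with the following consequence
(Corollary~\ref{cor:inj}).
\begin{theorem}
  Let $Z$ be a complex manifold and $\shc$ the sheaf of microfunctions
  of the underlying real manifold. Outside the zero section the stalks
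  of $\shc$ are injective modules over the stalks of $\D_Z$.
\end{theorem}
For holonomic modules the analogous vanishing with values in
distributions is known: see~\cite{K87} in the regular case
and~\cite{S13} in general. We only consider differential systems. We
make no claim about microdifferential systems or tempered
microfunctions.

\section{Notations}
We follow~\cite{KS90}. We let $\cor$ be a field and we write
$K\in\DC^{\geq q}$ if the complex $K$ has no cohomology in degrees $<q$.
Test functions are real valued and $C^\infty$. For $F\in\BDC(\cor_X)$
and a function $\varphi$ defined near $x$ we set
$$
\mo(F,\varphi)_x=(\rsect_{\{\varphi\geq\varphi(x)\}}F)_x .
$$
The microsupport $\MS(F)$ is the closure of the set of $d\varphi(x)$
such that $\mo(F,\varphi)_x\neq0$. For a subset $\Sigma$ of a manifold
and $p\in\Sigma$, the tangent cone $C_p(\Sigma)$ is the set of limits,
in a chart, of sequences $(p_\nu-p)/t_\nu$ with $p_\nu\in\Sigma$ and
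$t_\nu\to0^+$.

For $X$ open in $\R^n$ we denote by $J$ the space of jets $(p,A)$, where
$p=(x;\xi)\in T^*X$ and $A$ is a symmetric matrix. We set
$j_x\varphi=(d\varphi(x),\varphi''(x))\in J$. Tangent vectors to $T^*X$
are written $\theta=(\dot x,\dot\xi)$.

For $X$ open in $\C^n$ we set $a\cdot b=\sum a_jb_j$. We identify a
complex covector $\zeta$ with the real covector $\xi$ given by
$\langle\xi,u\rangle=2\re(\zeta\cdot u)$, so that $d\varphi$ corresponds
to $\partial\varphi$. We then write $\theta=(\dot z,\dot\zeta)$ and
$\sigma=\sum d\zeta_j\wedge dz_j$. The orthogonal of a complex subspace
is the same for $\sigma$ and for $\re\sigma$. The Euler vector at
$(z;\zeta)$ is $(0,\zeta)$.

For a coherent $\D_X$-module $\shm$ we set
$\Sol(\shm)=\Rhom_{\D_X}(\shm,\O_X)$ and $V=\car\shm$. We have
$\MS(\Sol(\shm))=V$ by~\cite[Th.~11.3.3]{KS90}. We let $\shn_k$ be the
left module associated with $\ext^k_{\D_X}(\shm,\D_X)$ and we set
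$V_k=\car\shn_k$. Then $V_k\subset V$ and $V_k$ has codimension $\geq k$
(see~\cite{K03}). Our statements are local, so we assume that $\shm$ and
the $\shn_k$ have finite free resolutions on $X$.

\section{Support of a cohomology class}
In this section $X$ is an open subset of $\R^n$ and $F\in\BDC(\cor_X)$.
We fix Borel subsets $\Sigma_i$, $i\in\N$, of $T^*X$ whose union
contains $\MS(F)$.

For two symmetric matrices $A,B$ we consider the Lagrangian plane
$$
\lambda(A,B)=\{(Bw,\,ABw-w);\; w\in\R^n\}.
$$
\begin{definition}
\label{def:crit}
  A jet $(p,A)$, with $p=(x;\xi)$, is \emph{$k$-critical} if there
  exists a symmetric matrix $B\geq0$ such that:
  \begin{itemize}
  \item[(a)] for some $i$ we have $p\in\Sigma_i$ and
    $\lambda(A,B)\subset C_p(\Sigma_i)$,
  \item[(b)] for each $\eps>0$ there exists a function $\psi$ with
    $j_x\psi=(p,A-(B+\eps)^{-1})$ and $H^k\mo(F,\psi)_x\neq0$.
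  \end{itemize}
  A family $(G_q)_{q\in\Z}$ of open subsets of $J$ is \emph{admissible}
  for $F$ if:
  \begin{itemize}
  \item[(G1)] $(p,A)\in G_q$ implies $(p,A+\ell\otimes\ell)\in G_{q-1}$
    for any linear form $\ell$,
  \item[(G2)] for any $k$, the set $G_{k+1}$ contains no $k$-critical
    jet.
  \end{itemize}
\end{definition}

We will use Alexandrov's theorem in the following form
(see~\cite[Th.~13.51]{RW98}). Let $c$ be a concave function on an open
ball. For almost every $v$ the function $c$ is differentiable at $v$ and
there exists a symmetric matrix $B\geq0$ such that
\begin{equation}
\label{eq:alex}
\begin{split}
c(v+w)&=c(v)+\langle\nabla c(v),w\rangle
  -\tfrac12\langle Bw,w\rangle+o(|w|^2),\\
\nabla c(v+w)&=\nabla c(v)-Bw+o(|w|).
\end{split}
\end{equation}
In the second line $v+w$ runs over the points of differentiability.

\begin{theorem}
\label{thm:key}
  Let $(G_q)$ be an admissible family. Let $g,h$ be functions on an open
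  subset $W$ of $X$ such that $K=\{h\geq0\geq g\}$ is compact. Assume
  that $j_x((1-t)h+tg)\in G_q$ for all $x\in K$ and $t\in[0,1]$. Then
  $$
  \rsect_{\{h\geq0\}}(\{g<0\};F)\in\DC^{\geq q}.
  $$
\end{theorem}
\begin{proof}
  The result is clear for $q\ll0$, because $F$ is bounded. We assume it
  is proved for all integers $<q$ and all $W,g,h$. We set $k=q-1$. Since
  $G_q\subset G_{q-1}$ by (G1), we only have to prove the vanishing in
  degree $k$.

  The complex only depends on the locally closed set $\{h\geq0>g\}$.
  Hence we may replace $W$ by a small relatively compact neighborhood of
  $K$. We then have $\max(-h,g)>\eta$ on $\partial W$, for some
  $\eta>0$, and we can find an open ball $D$ centered at $0$ such that
  \begin{equation}
  \label{eq:room}
  j_x((1-t)h+tg-\langle v,\cdot\rangle)\in G_q
  \qquad\text{for $x\in W$, $t\in[0,1]$, $v\in D$.}
  \end{equation}
  We define the subsets of $W$
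  $$
  U=\{g<0\},\qquad Z=\{h\geq0\},\qquad Z'=\{h\geq-\eta\}.
  $$
  The set $K'=Z'\cap\{g\leq0\}$ is compact. We set
  $g_v=g-\langle v,\cdot\rangle$. We say that a function $g_v-c$, with
  $v\in D$ and $c\in\R$, is \emph{allowed} if it is $\geq g$ on $W$. We
  let $\shu$ be the family of the sets $\{f<0\}$, for $f$ allowed. They
  are contained in $U$.

\medskip

(i) Let $r\geq1$ and let $f_0,\ldots,f_r$ be functions such that $f_0$
is allowed and each other $f_i$ is allowed or equal to $h$. We claim
that
\begin{equation}
\label{eq:corner}
\rsect_T\Big(\bigcap_{i=0}^r\{f_i<0\};F\Big)\in\DC^{\geq q-r}
\qquad\text{for $T=Z$ and for $T=Z'$.}
\end{equation}
We set $f^\eps=\eps\log\sum_ie^{f_i/\eps}$ and
$\pi_i=e^{(f_i-f^\eps)/\eps}$, so that $\sum\pi_i=1$. We have
$$
df^\eps=\sum_i\pi_i\,df_i,\qquad
(f^\eps)''=\sum_i\pi_if_i''
 +\frac1\eps\sum_i\pi_i\,(df_i-df^\eps)^{\otimes2}.
$$
The last sum is non-negative. Its rank is $\leq r$, because
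$\sum\pi_i(df_i-df^\eps)=0$. Hence, at each point, the jet of
$(1-t)h+tf^\eps$ is obtained from one of the jets~\eqref{eq:room} by
adding $r$ squares of linear forms. It belongs to $G_{q-r}$ by (G1).
Since $f^\eps\geq g$, the set $T\cap\{f^\eps\leq0\}$ is closed in $K'$.
The induction hypothesis, applied to $(f^\eps,h)$ or to
$(f^\eps,h+\eta)$, gives $\rsect_T(\{f^\eps<0\};F)\in\DC^{\geq q-r}$.

When $\eps$ decreases to $0$ the sets $\{f^\eps<0\}$ increase, and their
union is $\bigcap\{f_i<0\}$. A lower bound on the degrees is preserved
under increasing unions of open sets (\cite[Prop.~2.7.1]{KS90}). This
proves~\eqref{eq:corner}.

\medskip

(ii) We deduce two injectivity statements. For $U'\in\shu$ we have
$H^{k-1}_{Z'}(U'\cap\{h<0\};F)=0$, by~\eqref{eq:corner} with $r=1$.
Hence
\begin{equation}
\label{eq:inj1}
H^k_Z(U';F)\to H^k_{Z'}(U';F)\quad\text{is injective.}
\end{equation}
Now let $(U_i)$ be a subfamily of $\shu$, with union $N$. In the
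spectral sequence
$$
E_1^{r,s}=\prod H^s_Z(U_{i_0}\cap\cdots\cap U_{i_r};F)
\Rightarrow H^{r+s}_Z(N;F)
$$
we have $E_1^{r,k-r}=0$ for $r\geq1$, by~\eqref{eq:corner}. Hence
\begin{equation}
\label{eq:inj2}
H^k_Z(N;F)\to\prod_iH^k_Z(U_i;F)\quad\text{is injective.}
\end{equation}

\medskip

(iii) We assume that there exists a non-zero $\alpha\in H^k_Z(U;F)$. We
let $N$ be the union of the members of $\shu$ on which $\alpha$ vanishes
and we set $S=Z\setminus N$. By~\eqref{eq:inj2} we have $\alpha|_N=0$.
Hence $\alpha$ is the image of a class $\beta\in H^k_S(U;F)$. In
particular $S$ meets $U$. Since $S\cap\{g\leq0\}$ is compact, we can
write $\min_Sg=-3a$ with $a>0$.

We choose a ball $D'\subset D$ centered at $0$ such that
$|\langle v,x\rangle|<a$ for $v\in D'$ and $x\in W$. We define
$$
c(v)=\inf_Sg_v,\qquad v\in D'.
$$
This function is concave. We have $c(v)<-2a$ and the infimum is reached,
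at points of $U$ only. If it is reached at $x$, then
$c(v+w)\leq c(v)-\langle w,x\rangle$. Hence, if $c$ is differentiable at
$v$, it is reached only at the point $x(v)=-\nabla c(v)$. We set
$P(v)=dg_v(x(v))\in T^*X$.

\medskip

(iv) We consider $v\in D'$ where~\eqref{eq:alex} holds, and $\eps>0$. We
set $x_0=x(v)$ and
$$
f=g_v-c(v),\qquad
\psi(x)=f(x)-\tfrac12\langle(B+\eps)^{-1}(x-x_0),x-x_0\rangle .
$$
We claim that $H^k\mo(F,\psi)_{x_0}\neq0$.

For $x\in S$ and $w$ small, the inequality $g_{v+w}(x)\geq c(v+w)$
and~\eqref{eq:alex} give
$$
f(x)\geq\langle w,x-x_0\rangle-\tfrac12\langle(B+\eps)w,w\rangle .
$$
Taking $w=(B+\eps)^{-1}(x-x_0)$ we see that $\psi\geq0$ on $S\cap O$,
for a small closed ball $O\subset Z'$ centered at $x_0$. We define the
closed set $S'=S\cup(O\cap\{\psi\geq0\})$. Then
$S\subset S'\subset Z'$, and $S'$ coincides with $\{\psi\geq0\}$ near
$x_0$. Moreover $f>0$ on $S'\setminus\{x_0\}$, and $S'\cap\{f\leq a\}$
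is closed in $K'$. It follows that the sets $S'\cap\{f<\delta\}$,
$\delta>0$, form a basis of neighborhoods of $x_0$ in $S'$. Hence
$$
H^k\mo(F,\psi)_{x_0}\simeq\varinjlim_{\delta\to0}
H^k_{S'}(\{f<\delta\};F).
$$
Assume that this group is zero. Then the image of $\beta$ in
$H^k_{S'}(\{f<\delta\};F)$ vanishes for some $0<\delta\leq a$, and so
does the image of $\alpha$ in $H^k_{Z'}(\{f<\delta\};F)$. The function
$f-\delta$ is allowed. By~\eqref{eq:inj1} the class $\alpha$ vanishes on
$\{f<\delta\}$. Thus $x_0\in N$, which is false. This proves the claim.
In particular $P(v)=d\psi(x_0)\in\MS(F)$.

\medskip

(v) We restrict $P$ to a Borel subset of $D'$ of full measure on
which~\eqref{eq:alex} holds. There it is continuous, with values in
$\MS(F)$. Hence some $P^{-1}(\Sigma_i)$ has positive measure. We choose
a density point $v$ of this set which belongs to it, and we set
$A=g''(x(v))$. By~\eqref{eq:alex} we have
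$$
P(v+w)=P(v)+(Bw,\,ABw-w)+o(|w|).
$$
Since $v$ is a density point, any $w\in\R^n$ is a limit of vectors
$(v_\nu-v)/t_\nu$ with $v_\nu\in P^{-1}(\Sigma_i)$ and $t_\nu\to0^+$.
Hence $\lambda(A,B)\subset C_{P(v)}(\Sigma_i)$. Together with (iv) this
says that the jet $(P(v),A)$ is $k$-critical. But it belongs to
$G_{k+1}$ by~\eqref{eq:room}, and this contradicts (G2).
\end{proof}

\begin{corollary}
\label{cor:stalk}
  If $(G_q)$ is admissible and $j_x\varphi\in G_q$, then
  $\mo(F,\varphi)_x\in\DC^{\geq q}$.
\end{corollary}
\begin{proof}
  We take $h=\varphi-\varphi(x)$ and $g(y)=h(y)+\delta(|y-x|^2-\rho^2)$.
  The theorem applies for $\delta,\rho>0$ small. When $\rho\to0$ the
  sets $\{h\geq0>g\}$ form a basis of neighborhoods of $x$ in
  $\{h\geq0\}$.
\end{proof}

We also need a version with compact supports.
\begin{corollary}
\label{cor:compact}
  Let $(G_q)$ be admissible. Let $f_0,f_1$ be functions on an open set
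  $W$ such that $K=\{f_0\geq0\geq f_1\}$ is compact, and set
  $f_t=(1-t)f_0+tf_1$. Assume that $j_x(-f_t)\in G_q$ whenever $x\in K$,
  $t\in[0,1]$ and $f_t(x)=0$. Then
  $$
  \rsect_c(\{f_0\geq0>f_1\};F)\in\DC^{\geq q}.
  $$
\end{corollary}
\begin{proof}
  A subdivision $(t_i)$ of $[0,1]$ gives a filtration of
  $S=\{f_0\geq0>f_1\}$ by closed subsets, with successive differences
  $\{f_{t_i}\geq0>f_{t_{i+1}}\}$. It is enough to treat each of these
  sets. Each point of $\{f_{t_i}\geq0\geq f_{t_{i+1}}\}$ lies in $K$ and
  is a zero of some $f_t$ with $t\in[t_i,t_{i+1}]$. By compactness,
  taking a fine subdivision, we may thus assume that $j_x(-f_t)\in G_q$
  for all $x\in K$ and all $t$. We replace $W$ by a small relatively
  compact neighborhood of $K$. Then this condition holds on $W$, and
  $\{f_0\geq-\eps',\,f_1\leq0\}$ is compact for $\eps'>0$ small.

  The morphisms
  $F_{\{f_1<-\eps\}}\to\rsect_{\{f_1\leq-\eps\}}F\to F_{\{f_1<-\eps/2\}}$
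  give
  \begin{align*}
  H^j_c(S;F)
  &\simeq\varinjlim_{\eps}
    H^j_c(\{f_0\geq0\};\rsect_{\{f_1\leq-\eps\}}F)\\
  &\simeq\varinjlim_{\eps,\eps'}
    H^j_{\{f_1\leq-\eps\}}(\{f_0>-\eps'\};F).
  \end{align*}
  We conclude by Theorem~\ref{thm:key}, with $h=-f_1-\eps$ and
  $g=-f_0-\eps'$.
\end{proof}

\section{Morse index}
We keep the notations of the previous section. A jet $(p,A)$ defines a
quadratic form on $T_pT^*X$,
$$
Q_A(\dot x,\dot\xi)=\langle A\dot x-\dot\xi,\dot x\rangle .
$$
For a Lagrangian plane $\lambda$ we let $\ind(\lambda,A)$ be the number
of negative eigenvalues of $Q_A|_\lambda$. For $(p,A)=j_x\varphi$ we
call it the \emph{Morse index} of $\lambda$ with respect to $\varphi$.
The form $Q_A$ is the one given by the splitting of $T_pT^*X$ into the
tangent planes to the fiber and to the graph of $d\varphi$, so it does
not depend on the coordinates. If $\lambda$ is tangent to the conormal
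bundle of a submanifold $Y$, we recover the usual index of $\varphi|_Y$.

We let $\Lag$ be the closure of the set of pairs $(p,\lambda)$ such
that, for some $i$, $p\in\Sigma_i$ and $\lambda$ is a Lagrangian plane
contained in $C_p(\Sigma_i)$.
\begin{theorem}
\label{thm:index}
  Let $\Omega\subset T^*X$ be open and $a\in\Z$. Assume that
  $\mo(F,\psi)_y\in\DC^{\geq a}$ whenever $d\psi(y)\in\Omega$. If
  $p=d\varphi(x)\in\Omega$ and $H^j\mo(F,\varphi)_x\neq0$, then there
  exists $(p,\lambda)\in\Lag$ such that $\lambda$ has Morse index
  $\leq j-a$ with respect to $\varphi$.
\end{theorem}
The hypothesis means that $\Omega$ does not meet the truncated
microsupport $\MS_{a-1}(F)$ of~\cite{KMS03}. It holds with $\Omega=T^*X$
if $F\in\DC^{\geq a}$.
\begin{proof}
  We let $G_q$ be the set of jets $(p',A)$ with $p'\in\Omega$ and
  $\ind(\lambda,A)\geq q-a$ for all $(p',\lambda)\in\Lag$. It is open,
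  because the index is lower semi-continuous and $\Lag$ is proper over
  $T^*X$. Adding a square to a quadratic form lowers the index by at
  most $1$, which gives (G1). If a jet over $\Omega$ is $k$-critical,
  then $k\geq a$ by (b). On the plane $\lambda(A,B)$ we have
  $Q_A=\langle w,Bw\rangle\geq0$. Its index is thus $0<k+1-a$, and (G2)
  follows from (a). By Corollary~\ref{cor:stalk} we obtain
  $j_x\varphi\notin G_{j+1}$, as required.
\end{proof}
Taking all $\Sigma_i$ equal to $\MS(F)$ we obtain the first theorem of
the introduction. In particular the tangent cone of $\MS(F)$ contains a
Lagrangian plane at a dense set of points.

\section{Holomorphic solutions}
In this section $X$ is an open subset of $\C^n$ and $\cor=\C$.

\subsection{Bicharacteristic spaces}
Let $\Omega$ be an open subset of $T^*X$ which does not meet the zero
section, and let $V$ be a closed complex analytic subset of $\Omega$.
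\begin{definition}
  For $p\in\Omega$ we let $\Bic_p(V)$ be the set of limits of sequences
  $(T_{p_\nu}V)^\perp$, where the $p_\nu$ are regular points of $V$
  tending to $p$. It is empty if $p\notin V$.
\end{definition}
The set of pairs $(p,E)$ with $E\in\Bic_p(V)$ is closed, hence proper
over $\Omega$. By~\cite{W65} there exists a locally finite complex
stratification of $V$ which satisfies Whitney's condition (a). For a
point $p$ of a stratum $\Sigma$, any limit at $p$ of tangent spaces to
the open strata contains $T_p\Sigma$. Taking orthogonals we obtain:
\begin{equation}
\label{eq:whitney}
\text{a real Lagrangian plane $\lambda\subset T_p\Sigma$ contains some
$E\in\Bic_p(V)$.}
\end{equation}

\subsection{A Hermitian form}
Let $(p,A)=j_z\varphi$, with $p=(z;\zeta)$ and $\zeta\neq0$. We set
$N_p=\{u\in\C^n;\,\zeta\cdot u=0\}$ and
$\Lev_A(u)=\sum\varphi_{z_j\bar z_k}u_j\bar u_k$. For
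$\theta=(\dot z,\dot\zeta)$ and $u\in N_p$ we define
\begin{equation}
\label{eq:herm}
\shh_A(\theta,u)=\Lev_A(\dot z)+\Lev_A(u)
 +2\re\Big(\sum\varphi_{z_jz_k}\dot z_ju_k-\dot\zeta\cdot u\Big).
\end{equation}
This is a Hermitian form on $T_pT^*X\times\overline{N_p}$, where the bar
denotes the conjugate complex structure. Forms of this type are used for
simple characteristics in~\cite{P77,T89}. It has the following
expression in real terms. We set
$$
R_A(\theta,u)=\langle A(\dot z+u),\dot z+u\rangle
 -\langle\dot\xi,\dot z+2u\rangle .
$$
Since $\langle Au,u\rangle=2\Lev_A(u)+2\re\sum\varphi_{z_jz_k}u_ju_k$,
we have
\begin{equation}
\label{eq:mean}
2\shh_A(\theta,u)=\frac1{2\pi}\int_0^{2\pi}
R_A(e^{\ii\,t}\theta,e^{-\ii\,t}u)\,dt .
\end{equation}
\begin{definition}
  The jet $(p,A)$ is \emph{$q$-negative} (resp.\ \emph{$q$-positive})
  along $V$ if $\shh_A$ has at least $q$ negative (resp.\ positive)
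  eigenvalues on $E\times\overline{N_p}$, for each $E\in\Bic_p(V)$.
\end{definition}
These are open conditions. By~\eqref{eq:herm}, the jet $j_z\varphi$ is
$q$-positive along $V$ if and only if $j_z(-\varphi)$ is $q$-negative
along the image of $V$ by the antipodal map.

\subsection{Lower bound}
We consider the following condition on $F\in\BDC(\C_X)$.
\begin{itemize}
\item[(AG)] If $p=d\psi(z)\in\Omega$ and the Levi form of $\psi$ has at
  least $q\geq0$ negative eigenvalues on $N_p$, then
  $\mo(F,\psi)_z\in\DC^{\geq q+1}$.
\end{itemize}
The local theorem of Andreotti and Grauert says that $\O_X$ satisfies
(AG) (see~\cite{AG62} or~\cite[\S11.3]{KS85a}). The condition only
depends on the image of $F$ in $\BDC(X;\Omega)$. It is stable by
extensions and by the shift $[-1]$. Using a free resolution we see that
it holds for $\Sol(\shm)$, for any coherent module $\shm$.

\begin{proposition}
\label{prop:adm}
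  Assume that $F$ satisfies {\rm(AG)} and that
  $\MS(F)\cap\Omega\subset V$. For $q\in\Z$ let $G_{q+1}$ be the set of
  jets over $\Omega$ which are $q$-negative along $V$. Let the
  $\Sigma_i$ be the strata of $V$ and the complement of $\Omega$. Then
  the family $(G_q)$ is admissible for $F$.
\end{proposition}
\begin{proof}
  Let $\ell(u)=\re(b\cdot u)$. By~\eqref{eq:mean}, adding
  $\ell\otimes\ell$ to $A$ adds
  $\frac14|b\cdot\dot z+\overline{b\cdot u}|^2$ to $\shh_A$. This is a
  Hermitian form of rank $\leq1$, which gives (G1).

  Now assume that $(p,A)\in G_{k+1}$ is $k$-critical. Let $B$ and
  $\psi=\psi_\eps$ be as in Definition~\ref{def:crit}. By (AG) we have
  $k\geq1$. By~\eqref{eq:whitney} the plane $\lambda(A,B)$ contains some
  $E\in\Bic_p(V)$. For $\theta=(Bw,ABw-w)$ we have
  \begin{align*}
  R_A(\theta,u)+\eps|w|^2
  &=\langle(B+\eps)w,w\rangle+2\langle w,u\rangle+\langle Au,u\rangle\\
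  &\geq\langle(A-(B+\eps)^{-1})u,u\rangle
  =\langle\psi_\eps''u,u\rangle .
  \end{align*}
  Moreover $w=A\dot z-\dot\xi$, so that $|w|^2\leq2C|\theta|^2$ with $C$
  independent of $\eps$. Since $E$ is a complex subspace we may take the
  mean as in~\eqref{eq:mean}. We find
  \begin{equation}
  \label{eq:compare}
  \Lev_{\psi_\eps''}(u)\leq\shh_A(\theta,u)+C\eps|\theta|^2
  \qquad\text{for $\theta\in E$, $u\in N_p$.}
  \end{equation}
  By hypothesis $\shh_A$ is negative definite on a subspace of
  $E\times\overline{N_p}$ of dimension $k$. For $\eps$ small the right
  hand side of~\eqref{eq:compare} is still negative definite there.
  Hence this subspace projects injectively to $\overline{N_p}$, and the
  Levi form of $\psi_\eps$ is negative definite on its image. Now (AG)
  gives $H^k\mo(F,\psi_\eps)_z=0$, a contradiction. This proves (G2).
\end{proof}

\subsection{Duality}
We say that $G\in\BDC(\C_X)$ is \emph{almost free} if it is represented
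by a bounded complex whose terms are locally finite sums of sheaves
$\C_U$, with $U$ open. This holds for $\C_S$, if $S$ is locally closed.
It holds for any $\R$-constructible complex, by~\cite[Appendix]{KS96}.
\begin{lemma}
\label{lem:dual}
  Let $G$ be almost free and let $\shm$ be a coherent $\D_X$-module.
  Assume that $\rsect_c(X;G\otimes\Sol(\shn_k))\in\DC^{\geq n+k-q'}$ for
  all $k$. Then $H^j\RHom(G,\Sol(\shm))=0$ for $j>q'+1$.
\end{lemma}
\begin{proof}
  We let $\Omega_X$ be the sheaf of holomorphic $n$-forms and we set
  $$
  F^*=\Omega_X\otimes^L_{\D_X}\shm
  \simeq\Rhom_{\D_X^{op}}(\Rhom_{\D_X}(\shm,\D_X),\Omega_X).
  $$
  This complex is an iterated extension of the $\Sol(\shn_k)[k]$. Hence
  $H^i_c(X;G\otimes F^*)=0$ for $i<n-q'$.

  We use the given representative of $G$, a free resolution of $\shm$
  and the Dolbeault resolution of $\O_X$. Then $\RHom(G,\Sol(\shm))$ is
  represented by a complex $(K^\bullet,d)$ of Fr\'echet spaces, which
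  are countable products of spaces of $C^\infty$ forms on open sets. The
  dual spaces are sums of spaces of currents with compact support. The
  cohomology of the dual complex at $(K^j)'$ is thus
  $H^{n-j}_c(X;G\otimes F^*)$.

  For $j>q'+1$ the dual complex is exact at $(K^j)'$ and at
  $(K^{j-1})'$. By the first property and the Hahn--Banach theorem, the
  image of $d^{j-1}$ is dense in the kernel of $d^j$. By the second one,
  the transpose of $d^{j-1}$ has a weakly closed image. The closed range
  theorem then shows that $d^{j-1}$ has a closed image. Hence
  $H^j(K^\bullet)=0$.
\end{proof}

\begin{theorem}
\label{thm:hyp}
  Let $\shm$ be a coherent $\D_X$-module and let $\varphi$ be a function
  with $\varphi(z_0)=0$ and $d\varphi(z_0)\neq0$.

  {\rm(i)} If $j_{z_0}\varphi$ is $q$-negative along $V$, then
  $H^j\mo(\Sol(\shm),\varphi)_{z_0}=0$ for $j\leq q$.

  {\rm(ii)} If $j_{z_0}\varphi$ is $(n-1+k-q')$-positive along $V_k$ for
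  each $k$, then this group vanishes for $j>q'+1$.
\end{theorem}
\begin{proof}
  (i) follows from Proposition~\ref{prop:adm} and
  Corollary~\ref{cor:stalk}.

  (ii) We set $f_0=\varphi$, $f_1=\varphi+\delta(|z-z_0|^2-\rho^2)$ and
  $S=\{f_0\geq0>f_1\}$. The set $V_k$ is stable by the antipodal map.
  Hence, for $\delta,\rho>0$ small, the jets of all $-f_t$ on the ball
  $|z-z_0|\leq\rho$ are $(n-1+k-q')$-negative along $V_k$.
  Proposition~\ref{prop:adm} and Corollary~\ref{cor:compact} give
  $\rsect_c(S;\Sol(\shn_k))\in\DC^{\geq n+k-q'}$. By
  Lemma~\ref{lem:dual} we have $H^j_S(X;\Sol(\shm))=0$ for $j>q'+1$. We
  then let $\rho$ tend to $0$.
\end{proof}

\section{Contact transformation}
In this section we recall the classical transformation of microfunctions
into boundary values on a convex tube, and we compute $\shh$ in this
situation. We let $X$ be an open neighborhood of $0$ in $\C^n$. We set
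$M=X\cap\R^n$, $p=(0;\ii\,dz_n)$ and $Y=\C^n$, and we write
$z=(z',z_n)$. We consider
$$
\Theta=\{(z,w)\in X\times Y;\;
 w_n-z_n+\ii\,(w'-z')\cdot(w'-z')=0\},
$$
with its projections $\pi_X,\pi_Y$ to $X$ and $Y$. We define
$$
\Phi=R\pi_{X!}\pi_Y^{-1}[n-1],\qquad
\Phi'=R\pi_{Y!}\pi_X^{-1}[n-1],\qquad
\Psi=R\pi_{Y*}\pi_X^{!}[1-n].
$$
Adjunction and the projection formula give, for $S\subset Y$ locally
closed,
\begin{equation}
\label{eq:adj}
\begin{split}
\rsect_S(Y;\Psi F)&\simeq\RHom(\Phi\C_S,F),\\
\rsect_c(S;\Phi'F)&\simeq\rsect_c(X;\Phi\C_S\otimes F).
\end{split}
\end{equation}
The conormal bundle of $\Theta$ defines a complex contact transformation
on $\{\zeta_n\neq0\}$:
$$
\chi(z;\zeta)=(w;\zeta),\qquad
w'=z'+\frac{\zeta'}{2\ii\,\zeta_n},\qquad
w_n=z_n+\ii\,\frac{\zeta'\cdot\zeta'}{4\zeta_n^2}.
$$
It commutes with the antipodal map. We set
$$
\varphi(w)=2|\im w'|^2-2\im w_n,\qquad
\Lambda=\{(x;\ii\,\eta)\in T^*_MX;\;\eta_n=1\}.
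$$
Then $\chi(\Lambda)=\{d\varphi(w);\,\varphi(w)=0\}$ and
$\chi(p)=d\varphi(0)$.

We use the following facts, from~\cite[Th.~7.2.1 and 11.4.9]{KS90}. Over
$\{\zeta_n\neq0\}$ the functors $\Psi$ and $\Phi'$ transform
microsupports by $\chi$, and $\Psi$ preserves $\mu hom$. We have
$\Psi\O_X\simeq\O_Y$ in $\BDC(Y;\chi(p))$ and $\Phi'\O_X\simeq\O_Y$ in
$\BDC(Y;-\chi(p))$. Using free resolutions we deduce that
Proposition~\ref{prop:adm} applies
\begin{equation}
\label{eq:applies}
\begin{split}
&\text{to $\Psi\Sol(\shm)$ and $\chi(V)$, near $\chi(p)$,}\\
&\text{to $\Phi'\Sol(\shn_k)$ and $\chi(V_k)$, near $-\chi(p)$.}
\end{split}
\end{equation}

\begin{lemma}
\label{lem:qct}
  We have
  $\ext^j_{\D_X}(\shm,\shc_M)_p\simeq H^{j+1}\mo(\Psi\Sol(\shm),\varphi)_0$.
\end{lemma}
\begin{proof}
  Near $\chi(p)$ the complex $\Psi\C_M$ is simple along the conormal
  bundle of $\{\varphi=0\}$. Hence it is isomorphic to
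  $\C_{\{\varphi=0\}}[a]$ in $\BDC(Y;\chi(p))$, for some $a$
  (\cite[Prop.~6.6.1 and \S7.5]{KS90}). This gives
  $\mu_M(F)_p\simeq\mo(\Psi F,\varphi)_0[-a]$ for any $F$. Now
  $\mu_M(\O_X)_p\simeq\shc_{M,p}[-n]$, and $\mo(\O_Y,\varphi)_0$ is
  concentrated in degree $1$ because $\{\varphi<0\}$ is convex. Hence
  $a=n-1$. We conclude by taking $F=\Sol(\shm)$.
\end{proof}

\begin{definition}
  At a point of $T^*_MX$ we let $\theta\mapsto\theta^c$ be the
  conjugation with respect to the tangent space of $T^*_MX$. The
  \emph{generalized Levi form} is $\shl(\theta)=\sigma(\theta^c,\theta)$.
\end{definition}
In our coordinates we have
$\theta^c=(\overline{\dot z},-\overline{\dot\zeta})$ and
\begin{equation}
\label{eq:levi}
\shl(\theta)=-2\re(\dot\zeta\cdot\overline{\dot z}).
\end{equation}
We use this formula to define $\shl$ at all points $p'$ near $p$.
Another smooth extension would differ from it by $O(\dist(p',T^*_MX))$.

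For $p'=(z;\zeta)$ near $p$ we consider the pairs $(\theta,u)$ with
$\zeta\cdot\dot z=0$ and $\zeta\cdot u=0$. The first condition holds on
the bicharacteristic spaces of a conic variety, since the Euler vector
is tangent to such a variety. We set
$$
b=\dot\zeta'-(\dot\zeta_n/\zeta_n)\,\zeta',\qquad
\kappa(\theta,u)=\overline{u'}-\dot z'-b/2 .
$$
\begin{lemma}
\label{lem:form}
  The form $\shh$ of the jet $(\chi(p'),\varphi'')$ satisfies
  $$
  \shh(d\chi(\theta),u)=\shl(\theta)+|\kappa(\theta,u)|^2
   +O\big(\dist(p',\Lambda)\,(|\theta|^2+|u|^2)\big).
  $$
\end{lemma}
\begin{proof}
  The forms involved depend smoothly on $p'$, so it is enough to prove
  the equality for $p'=(x;\ii\,\eta)\in\Lambda$. We then have
  $\dot w'=\dot z'-b/2$ and $\dot\zeta\cdot u=b\cdot u'$. Since
  $2|\im w'|^2=|w'|^2-\re(w'\cdot w')$, formula~\eqref{eq:herm} gives
  \begin{align*}
  \shh&=|\dot w'|^2+|u'|^2-2\re((\dot w'+b)\cdot u')\\
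  &=|\dot z'-b/2|^2-|\dot z'+b/2|^2+|\kappa|^2
  =-2\re(b\cdot\overline{\dot z'})+|\kappa|^2 .
  \end{align*}
  Finally $\dot z_n=-\eta'\cdot\dot z'$ and $\eta'$ is real, so that
  $b\cdot\overline{\dot z'}=\dot\zeta\cdot\overline{\dot z}$.
\end{proof}

\section{Microfunction solutions}
In this section $M$ is a real analytic manifold, $X$ is a
complexification of $M$ and $p\in T^*_MX$ is outside the zero section.
\begin{theorem}
\label{thm:main}
  Let $\shm$ be a coherent $\D_X$-module and let $q,q'\geq0$ be
  integers.

  {\rm(i)} Assume that $\shl$ has at least $q$ negative eigenvalues on
  each $E\in\Bic_p(V)$. Then $\ext^j_{\D_X}(\shm,\shc_M)_p=0$ for $j<q$.

  {\rm(ii)} Assume that, for each $k$, $\shl$ has at least $k-q'$
  positive eigenvalues on each $E\in\Bic_p(V_k)$. Then
  $\ext^j_{\D_X}(\shm,\shc_M)_p=0$ for $j>q'$.

  {\rm(iii)} The conclusion of {\rm(ii)} also holds if, for each $k$,
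  the following two conditions are satisfied. No $E\in\Bic_p(V_k)$
  contains the Euler vector. There exists $C>0$ such that, for each
  regular point $p'$ of $V_k$ near $p$, the space $(T_{p'}V_k)^\perp$
  has a complex subspace of dimension $\geq k-q'$ on which
  \begin{equation}
  \label{eq:weak}
  \shl(\theta)\geq-C\dist(p',T^*_MX)\,|\theta|^2 .
  \end{equation}
\end{theorem}
\begin{proof}
  We choose coordinates as in the previous section. Let $E$ be a
  bicharacteristic space at $p$. The map
  $(\theta,u)\mapsto(\theta,\kappa)$ identifies
  $E\times\overline{N_{\chi(p)}}$ with $E\times\C^{n-1}$. By
  Lemma~\ref{lem:form} the form $\shh$ of $j_0\varphi$ then becomes the
  direct sum of $\shl|_E$ and of a positive definite form of rank $n-1$.

\medskip

(i) It follows that $j_0\varphi$ is $q$-negative along $\chi(V)$.
By~\eqref{eq:applies} and Corollary~\ref{cor:stalk} we have
$\mo(\Psi\Sol(\shm),\varphi)_0\in\DC^{\geq q+1}$. We conclude by
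Lemma~\ref{lem:qct}.

\medskip

(ii) We set $f_1=\varphi+\delta(|w|^2-\rho^2)$ and
$S=\{\varphi\geq0>f_1\}$. It is enough to prove that, for some
$\delta>0$ and all small $\rho>0$,
\begin{equation}
\label{eq:goal}
\rsect_c(S;\Phi'\Sol(\shn_k))\in\DC^{\geq n+k-q'}
\qquad\text{for all $k$.}
\end{equation}
Indeed $S$ is bounded and semi-algebraic, so $\Phi\C_S$ is
$\R$-constructible. By~\eqref{eq:adj} and Lemma~\ref{lem:dual} we then
have $H^j_S(Y;\Psi\Sol(\shm))=0$ for $j>q'+1$. We let $\rho$ tend to $0$
and apply Lemma~\ref{lem:qct}.

Under the hypothesis of (ii) the jet $j_0\varphi$ is
$(n-1+k-q')$-positive along $\chi(V_k)$. For $\delta$ and $\rho$ small
we obtain~\eqref{eq:goal} from~\eqref{eq:applies} and
Corollary~\ref{cor:compact}, with $f_0=\varphi$.

\medskip

(iii) We prove~\eqref{eq:goal} with $\delta=1$. For $0<s\leq1/2$ we set
$f_0=\varphi+s|w|^2$ and $S_s=\{f_0\geq0>f_1\}$. These sets are closed
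in $\{f_1<0\}$ and decrease to $S$ when $s\to0$. Hence
$H^j_c(S;\cdot)\simeq\varinjlim_sH^j_c(S_s;\cdot)$. The functions $f_t$
of Corollary~\ref{cor:compact} are
$$
f_t=\varphi+\tau|w|^2-t\rho^2,\qquad\tau=s+t(1-s).
$$
We have $\tau>0$ and $t\leq\tau\leq1$. On $\{f_0\geq0\geq f_1\}$ we have
$|w|^2\leq2\rho^2$. By~\eqref{eq:applies} and
Corollary~\ref{cor:compact} it is enough to check the following, for
$\rho$ small independently of $s$ and $t$: if $|w|^2\leq2\rho^2$ and
$f_t(w)=0$, then $j_wf_t$ is $(n-1+k-q')$-positive along $\chi(V_k)$.

At such a point we have $|\varphi(w)|\leq2\tau\rho^2$ and
$|\partial f_t(w)-\partial\varphi(w)|\leq2\tau\rho$. Hence
$p'=\chi^{-1}(df_t(w))$ is close to $p$ and satisfies
$\dist(p',\Lambda)\leq C_1\tau\rho$. Here and below the constants do not
depend on $s,t,\rho,w$. Let $E\in\Bic_{p'}(V_k)$. Passing to the limit
in the hypothesis, we find a subspace $E'\subset E$ of dimension
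$\geq k-q'$ on which~\eqref{eq:weak} holds. The term $\tau|w|^2$ adds
$\tau(|\dot w|^2+|u|^2)$ to $\shh$. By Lemma~\ref{lem:form} the form
$\shh$ of $j_wf_t$ thus satisfies, for $\theta\in E'$ and
$u\in N_{\chi(p')}$,
$$
\shh(d\chi(\theta),u)\geq
\tau\big(|\dot w|^2+|u|^2+|\kappa|^2\big)
-C_2\tau\rho\,(|\theta|^2+|u|^2).
$$
At the point $p$ the expression $|\dot w|^2+|u|^2+|\kappa|^2$ vanishes
only if $u=0$, $\dot z=0$ and $\dot\zeta'=0$. The last two conditions
mean that $\theta$ is a multiple of the Euler vector. By the hypothesis
and by compactness, this expression is $\geq c(|\theta|^2+|u|^2)$, for
some $c>0$, whenever $p'$ is near $p$ and $\theta$ lies in a
bicharacteristic space of $V_k$. For $\rho<c/C_2$ the form $\shh$ is
therefore positive definite on $d\chi(E')\times\overline{N_{\chi(p')}}$.
This space has dimension $\geq n-1+k-q'$, as required.
\end{proof}

Since the elements of $\Bic_p(V_k)$ have dimension $\geq k$, parts (i)
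and (ii) imply the second theorem of the introduction. We note that the
Hamiltonian vector at $p$ of a function vanishing on $V$ belongs to all
bicharacteristic spaces of $V$ and of the $V_k$. Hence, for
$\D$-modules, our hypotheses follow from those of~\cite{SKK73}.

For a single equation we obtain for example the following result. There
is no condition on the relative position of the factors, nor on the
lower order terms. We set
$\{f,g\}=\sum(f_{\eta_j}g_{x_j}-f_{x_j}g_{\eta_j})$.
\begin{corollary}
  Let $P$ be a differential operator with analytic coefficients and let
  $p=(x_0;\ii\,\eta_0)$. Assume that near $(x_0,\eta_0)$ the principal
  symbol of $P$ is a product of analytic functions $a_1,\ldots,a_r$, not
  necessarily distinct, which vanish at this point.

  {\rm(i)} If $\{\re a_i,\im a_i\}(x_0,\eta_0)>0$ for all $i$, then $P$
  is injective on $\shc_{M,p}$.

  {\rm(ii)} Assume that, for all $i$, $da_i(x_0,\eta_0)$ is not a
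  multiple of $\eta_0\cdot dx$ and $\{\re a_i,\im a_i\}\leq C|a_i|$ on a
  real neighborhood of $(x_0,\eta_0)$. Then $P$ is surjective on
  $\shc_{M,p}$.
\end{corollary}
\begin{proof}
  We take $\shm=\D_X/\D_XP$, so that $V_1=V$ and the other $V_k$ are
  empty. The bicharacteristic spaces are the lines spanned by the
  Hamiltonian vectors $\theta_i$ of the functions $a_i(z,-\ii\,\zeta)$,
  at their zeros. At the points of $T^*_MX$ formula~\eqref{eq:levi}
  gives $\shl(\theta_i)=-2\{\re a_i,\im a_i\}$. Hence (i) follows from
  Theorem~\ref{thm:main}~(i). If $p'$ is a complex zero of the $i$-th
  function, then $|a_i|=O(\dist(p',T^*_MX))$ at the point of $T^*_MX$
  nearest to $p'$. Hence the hypothesis of (ii) gives~\eqref{eq:weak},
  and Theorem~\ref{thm:main}~(iii) applies with $q'=0$.
\end{proof}

We end with holomorphic systems, for which no hypothesis is needed.
\begin{corollary}
\label{cor:inj}
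  Let $Z$ be a complex manifold and let $M$ be the underlying real
  analytic manifold. Let $p\in T^*_MX$ be a non-zero covector over
  $z\in Z$. For any coherent $\D_Z$-module $\shn$ we have
  $$
  \operatorname{Ext}^j_{\D_{Z,z}}(\shn_z,\shc_{M,p})=0
  \qquad\text{for $j>0$.}
  $$
  Hence $\shc_{M,p}$ is an injective $\D_{Z,z}$-module.
\end{corollary}
\begin{proof}
  We take $X=Z\times\overline Z$ and $\shm=\D_X\otimes_{\D_Z}\shn$.
  Since $\D_X$ is flat over $\D_Z$, the group in the statement is
  $\ext^j_{\D_X}(\shm,\shc_M)_p$, and each $V_k$ has the form
  $W_k\times T^*\overline Z$.

  The product $T^*X=T^*Z\times T^*\overline Z$ splits the tangent bundle
  into two subbundles $T_1$ and $T_2$, orthogonal for $\sigma$. All
  bicharacteristic spaces of the $V_k$ lie in $T_1$. Along $T^*_MX$ the
  conjugation exchanges $T_1$ and $T_2$, so $\shl$ vanishes on $T_1$
  there. Hence~\eqref{eq:weak} holds on the whole of $T_1$ near $p$.
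  Both components of $p$ are non-zero, so the Euler vector is not in
  $T_1$. Since $V_k$ has codimension $\geq k$,
  Theorem~\ref{thm:main}~(iii) applies with $q'=0$.

  The ring $\D_{Z,z}$ is Noetherian, so any cyclic module over it is the
  stalk of a coherent module. The last assertion follows from Baer's
  criterion.
\end{proof}

\end{document}
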